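\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\Q}{\mathbb Q}
\newcommand{\A}{\mathbb A}
\newcommand{\PP}{\mathbb P}
\newcommand{\G}{\mathcal G}
\newcommand{\LL}{\mathcal L}
\newcommand{\ol}{\overline}
\newcommand{\wt}{\widetilde}
\newcommand{\sm}{\setminus}
\DeclareMathOperator{\Cor}{Cor}
\DeclareMathOperator{\coLie}{coLie}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Sp}{sp}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\sign}{sign}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\RHom}{RHom}

\begin{document}
\title{On the reduction of Goncharov's program to cohomological degree one}
\author{Claude}
\date{Autonomous unpublished manuscript}
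\maketitle

\begin{abstract}
The cohomology of the Goncharov Lie coalgebra of a field is conjectured to be its rational $K$-theory. We prove that if this holds in degree one for all fields of characteristic zero, then it holds in all degrees. The same hypothesis implies the $K(\pi,1)$-conjecture for mixed Tate motives and Goncharov's universality conjecture. The degree one case itself remains open.
\end{abstract}

\tableofcontents

\section{Introduction}

All fields in this paper have characteristic zero, and all coefficients are rational. For a field $F$, A.~Kupers, D.~Rudenko and I.~Sierra \cite{KRS1} introduced the Goncharov Lie coalgebra $\G(F)=\bigoplus_{n\geq1}\G_n(F)$. We use only its presentation \cite[Theorem C]{KRS1}.

Call a tuple $x=(x_0,\dots,x_n)$ \emph{non-constant} if its entries are not all equal. The space $\G_n(F)$ is generated by elements $[x]$, one for each non-constant $x\in F^{n+1}$, with the following relations.
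\begin{enumerate}
\item[(R1)] $[x_0+b,\dots,x_n+b]=[x_0,\dots,x_n]$ for $b\in F$.
\item[(R2)] $[x_0,x_1,\dots,x_n]=[x_1,\dots,x_n,x_0]$.
\item[(R3)] For $0<p<n$, the sum of $[x_0,w]$ over all shuffles $w$ of $(x_1,\dots,x_p)$ and $(x_{p+1},\dots,x_n)$ is zero.
\item[(R4)] For non-constant $x$ and $y$ we have the \emph{decomposition relation}
$$[x]-[y]=\sum_{\iota\in T(n)}\sign(\iota)\,[0,x_\iota/y_\iota].$$
\end{enumerate}
Here $T(n)$ is a finite set of sequences $\iota=((i_1,j_1),\dots,(i_n,j_n))$, described in Section \ref{sec:r}. We write $x_\iota=(x_{i_1}-x_{j_1},\dots,x_{i_n}-x_{j_n})$. The division is entrywise, and terms with a zero denominator are omitted. One has $\G_1(F)=F^\times_\Q$. Tuples with distinct entries span $\G_n(F)$, and their cobracket is
\begin{equation}\label{eq:cobracket}
\delta[x_0,\dots,x_n]=\sum_{j=0}^n\sum_{i=1}^{n-1}[x_j,x_{j+1},\dots,x_{j+i}]\wedge[x_j,x_{j+i+1},\dots,x_{j+n}],
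\end{equation}
with indices modulo $n+1$. Let $H^i(\G(F))_n$ be the weight $n$ part of the Chevalley--Eilenberg cohomology. The following is the functorial form of \cite[Conjecture A.b]{KRS1}.

\begin{conjecture}\label{conj:K}
For $1\le i\le n$ there is a functorial isomorphism
$$K_{2n-i}^{(n)}(F)\cong H^i(\G(F))_n.$$
\end{conjecture}

The left hand side is the motivic cohomology group $H^i(F,\Q(n))$. These groups are the cohomology of a commutative dg-algebra $A(F)$. Let $L(F)$ be its complex of derived indecomposables, and put $\LL(F)=H^1L(F)$. This is the motivic Lie coalgebra, as in \cite{BK}. In Section \ref{sec:r} we construct a morphism
$$r\colon\G(F)\to\LL(F)$$
sending $[x]$ to the motivic correlator. Its image is the span of the motivic multiple polylogarithms with arguments in $F$. Three older conjectures are stated in these terms.
\begin{itemize}
\item \emph{Beilinson--Soul\'e vanishing} says that $H^i(F,\Q(n))=0$ for $i\le0<n$. When it holds, mixed Tate motives over $F$ form an abelian category, equivalent to finite-dimensional graded $\LL(F)$-comodules \cite{KM,EL}.
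\item The \emph{$K(\pi,1)$-conjecture} \cite{BK} says that $H^iL(F)=0$ for $i\ne1$. It implies that Ext groups in this abelian category compute motivic cohomology.
\item Goncharov's \emph{universality conjecture} \cite[Conjecture 17a]{Gon95} says that $r$ is surjective.
\end{itemize}

For number fields the first two follow from Borel's theorem \cite{Bor}. Universality and Conjecture \ref{conj:K} were proved for number fields in \cite{KRS2}, using the cohomology of arithmetic groups. For arbitrary fields Conjecture \ref{conj:K} is known in the two top degrees, and there is a partial result for $i=1$, $n=3$; see \cite[\S1.1.4]{KRS1} and the references there. We show that all four conjectures are controlled by the case $i=1$.

\begin{theorem}\label{th:main}
The following statements are equivalent. Each is understood for all fields $F$ of characteristic zero and all weights.
\begin{enumerate}
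\item[(i)] Conjecture \ref{conj:K} holds for $i=1$.
\item[(ii)] Beilinson--Soul\'e vanishing holds, and $\G(F)\to\G(E)$ is injective for every finite extension $E/F$.
\item[(iii)] Beilinson--Soul\'e vanishing holds, and for $n\ge2$ every $\xi\in\G_n(F(t))$ with $\delta\xi=0$ comes from $\G_n(F)$.
\item[(iv)] The $K(\pi,1)$-conjecture holds and $r$ is an isomorphism.
\end{enumerate}
\end{theorem}

Statement (iv) identifies $A(F)$ with the Chevalley--Eilenberg complex of $\G(F)$. It therefore gives Conjecture \ref{conj:K} in all degrees, universality, and the description of mixed Tate motives as $\G(F)$-comodules proposed in \cite[Conjecture A.a]{KRS1}.

We do not prove any of (i)--(iv), so the conjectures themselves remain open. The theorem says that, beyond Beilinson--Soul\'e vanishing, only an elementary question about (R1)--(R4) is left: does a relation which can be derived over a finite extension also have a derivation over the ground field?

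The main step works one weight at a time. It shows that completeness of the relations in lower weights forces completeness of the generators in the next weight.

\begin{theorem}\label{th:weight}
Let $n\ge1$. Assume that, for all fields of characteristic zero, Beilinson--Soul\'e vanishing holds in weights $\le n$ and $r$ is injective in weights $<n$. Then, for all such fields, $r$ is surjective in weights $\le n$, and $H^iL_m(F)=0$ for $i\ge2$ and $m\le n+1$.
\end{theorem}

\subsection{The idea of the proof}

Three functors of $F$ measure the failure of (iv) in weight $n$: the truncation $\tau^{\ge2}L_n$, the cokernel of $r$, and the kernel of $r$. We prove that $L_n$ admits no non-zero derived morphism to a functor which is invariant under $F\subset F(t)$ (Theorem \ref{th:vanishing}). This is a version for fields of Suslin's rational contractibility \cite{Sus03}. It reduces the problem to the invariance of the three functors.

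To pass from $F$ to $F(t)$ we remove the closed points of the affine line in order of degree, following Milnor \cite{Mil} and Bass--Tate \cite{BT}. Rudenko \cite{Rud} applied this method to the top degrees of the polylogarithmic complex. It settles the first functor.

The cokernel of $r$ is harder. Its invariance is clear over an algebraically closed field, so we need to descend from $\ol F$ to $F$. By Zorn's lemma it is enough to treat an extension $E=F[t]/(P)$ whose degree $d>1$ is as small as possible. Then all polynomials of degree $<d$ split. Generators of $\G(E)$ lift to such polynomials, but the obvious lifts of (R4) have singularities of larger degree. We show that all relations follow from some which lift to polynomials of degree $\le d$ (Theorem \ref{th:special}). We integrate these lifts on an auxiliary surface, and a reciprocity law on $\PP^1$ then gives the descent.

Theorems \ref{th:r}, \ref{th:special} and \ref{th:vanishing} do not depend on any conjecture.

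\subsection{The structure of the paper}

Section \ref{sec:prelim} describes how $L$ changes when a divisor is removed. Section \ref{sec:r} constructs $r$, and Section \ref{sec:special} reduces the set of relations. The descent is proved in Section \ref{sec:descent} and the vanishing theorem in Section \ref{sec:vanishing}. Section \ref{sec:proof} combines these results.

\section{List of notations}

\begin{itemize}
\item $A(X)$ -- the motivic dg-algebra of $X$. A subscript $n$ denotes the part of weight $n$.
\item $L(X)$, $\LL(X)$ -- its derived indecomposables and their first cohomology.
\item $\coLie(V)$ -- the cofree Lie coalgebra on $V$. It is spanned by words $(v_1|\dots|v_n)$ modulo shuffles, with cobracket $\sum_{0<i<n}(v_1|\dots|v_i)\wedge(v_{i+1}|\dots|v_n)$.
\item $\Sp_\pi$ -- specialization along $\pi=0$. On a line with coordinate $t$, we write $\Sp_a$ when $\pi=t-a$ and $\Sp_\infty$ when $\pi=1/t$.
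\item $I(X,Z)$ -- the kernel of the restriction $\LL(X)\to\LL(Z)$.
\item $\Cor(x)=r[x]$ -- the motivic correlator.
\item $\wt x$ -- the lift of $x\in F[t]/(P)$ to a polynomial of degree $<\deg P$.
\end{itemize}

\section{Preliminary definitions and lemmas}\label{sec:prelim}

\subsection{Indecomposables}

By an \emph{algebra} we mean a commutative dg-algebra $B=\Q\oplus\bigoplus_{n\ge1}B_n$ graded by weight. Tensor products are derived. The complex $L(B)$ is the Harrison complex, normalized so that $H^*L(B)$ is the space of generators of a minimal model. The quadratic part of the differential of this model makes $\LL(B)=H^1L(B)$ a Lie coalgebra. For minimal and relative minimal models see \cite{KM,EL}. We use the following standard facts.
\begin{enumerate}
\item[(A1)] A morphism $B\to B'$ gives a triangle $L(B)\to L(B')\to L(B'\otimes_B\Q)$.
\item[(A2)] $L_n(B)[1]$ has a finite functorial filtration whose graded pieces are the weight $n$ parts of $\coLie_k(B_{>0}[1])$. In particular, if $H^iB_m=0$ for $i\le0$ and $1\le m\le n$, the same holds for $L_m(B)$.
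\item[(A3)] If $B_1,\dots,B_n$ have cohomology only in degree $1$, then so do $L_1(B),\dots,L_n(B)$. A morphism of two such algebras which is surjective on $H^1$ in weights $\le n$ is surjective on $\LL$ in these weights. Both claims follow from (A2).
\item[(A4)] If $L_1(B),\dots,L_n(B)$ have cohomology only in degree $0$, then $H^*B\cong\Sym(H^0L(B))$ in weights $\le n$.
\end{enumerate}
For a positively graded Lie coalgebra $\mathcal M$, the \emph{symbol} is the unique morphism of graded Lie coalgebras $\mathcal M\to\coLie(\mathcal M_1)$ which is the identity in weight one.

Our schemes are connected, and are localizations of smooth varieties over fields. We use rational motives with the six functors, absolute purity and continuity \cite[Chapter 14]{CD}. Put $A(X)=\bigoplus_{n\ge0}R\Gamma(X,\Q(n))$, and abbreviate $L(A(X))$ and $\LL(A(X))$ to $L(X)$ and $\LL(X)$. Thus $\LL_1(X)=\mathcal O(X)^\times_\Q$. These functors commute with the filtered colimits of rings used below. We say that $X$ is \emph{$n$-aspherical} if $H^iL_m(X)=0$ for $i\ne1$ and $m\le n$.

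\subsection{Specialization}

Let $D\subset X$ be a simple normal crossing divisor and $j\colon X\sm D\to X$ the inclusion. Let $i\colon S\to X$ map into a single stratum, near which $D$ is given by $\pi_1\cdots\pi_k=0$. By purity, $i^*j_*\Q$ is the exterior algebra on the classes of the $\pi_l$, which have weight one and degree one. We obtain a morphism of algebras
\begin{equation}\label{eq:sp}
A(X\sm D)\to A(S)\otimes\Lambda(\pi_1,\dots,\pi_k).
\end{equation}
For $k=1$, killing the generator $\pi$ gives the \emph{specialization} $\Sp_\pi\colon A(X\sm D)\to A(S)$. It extends the restriction from $X$. In this case \eqref{eq:sp} induces a morphism to a direct sum of Lie coalgebras
\begin{equation}\label{eq:spord}
(\Sp_\pi,\ord_\pi)\colon\LL(X\sm D)\to\LL(S)\oplus\Q\pi.
\end{equation}

For $n\ge2$, the target of \eqref{eq:sp} has the same $L_n$ as its subalgebra $A(S)$. So any $\xi\in\LL_n(X\sm D)$ has a \emph{value} $\xi(i)\in\LL_n(S)$. It does not depend on the $\pi_l$, and is compatible with pullback in $S$.

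\begin{lemma}\label{lem:values}
Let $(X',D')$ be another such pair, and let $f\colon X'\to X$ map $X'\sm D'$ into a single stratum. Let $\xi\in\LL_n(X\sm D)$ with $n\ge2$, and let $\xi'\in\LL_n(X'\sm D')$ be its value. Then $\xi'(p)=\xi(f\circ p)$ for every field-valued point $p$ of $X'$.
\end{lemma}

\begin{proof}
Restrict the adjunction morphism $f^*j_*\Q\to j'_*j'^*f^*j_*\Q$ to $p$. We get a morphism of $A(p)$-algebras between two exterior algebras on generators of weight one. It induces the identity of $L_n(p)$. The image of $\xi$ in the source is $\xi(f\circ p)$, and its image in the target is $\xi'(p)$.
\end{proof}

\subsection{Removing a divisor}

Let $Z\subset X$ be a connected regular divisor. Put
$$B(X,Z)=A(X\sm Z)\otimes_{A(X)}\Q,\qquad R(X,Z)=A(Z)\otimes_{A(X)}\Q.$$
The Gysin triangle $A(X)\to A(X\sm Z)\to A(Z)(-1)[-1]$ is a triangle of $A(X)$-modules. Hence
\begin{equation}\label{eq:gysin}
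B(X,Z)_m\simeq R(X,Z)_{m-1}[-1]\qquad(m\ge1).
\end{equation}
We call the pair $(X,Z)$ \emph{$n$-good} if $X$ and $Z$ are $(n-1)$-aspherical and $\LL(X)\to\LL(Z)$ is surjective in weights $<n$.

\begin{lemma}\label{lem:divisor}
Let $(X,Z)$ be $n$-good and $1\le m\le n$. Then $B(X,Z)_m$ has cohomology only in degree $1$, equal to $\Sym(I(X,Z))_{m-1}$. The map $H^iL_m(X)\to H^iL_m(X\sm Z)$ is bijective for $i\ne1,2$, and there is an exact sequence
$$0\to\LL_m(X)\to\LL_m(X\sm Z)\to\LL_m(B(X,Z))\to H^2L_m(X)\to H^2L_m(X\sm Z)\to0.$$
\end{lemma}

\begin{proof}
By (A1), in weights $<n$ the complex $L(R(X,Z))$ is $I(X,Z)$ placed in degree $0$. The first claim follows from (A4) and \eqref{eq:gysin}. The others follow from (A3) and (A1).
\end{proof}

Let $\Sigma\subset\mathcal O(S)$ be a set of functions whose pairwise differences are units. We call $X=\A^1_S\sm\bigcup_{a\in\Sigma}\{s=a\}$ a \emph{split line} over $S$. The \emph{word} of $\xi\in\LL(X)$ is the element of $\coLie(\Q[\Sigma])$ obtained by applying $f\mapsto\sum_a\ord_a(f)\,a$ to every letter of its symbol.

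\begin{lemma}\label{lem:split}
For a split line we have $H^iL(X)=H^iL(S)$ for $i\ne1$. The map $\Sp_\infty$ and the word give an isomorphism $\LL(X)\cong\LL(S)\oplus\coLie(\Q[\Sigma])$ of vector spaces.
\end{lemma}

\begin{proof}
We may assume that $\Sigma$ is finite. By homotopy invariance and the Gysin triangle, the part of positive weight of $A(X)\otimes_{A(S)}\Q$ is $\Q[\Sigma]$, in weight one and degree one. The indecomposables of this algebra are $\coLie(\Q[\Sigma])$ in degree $1$. The triangle (A1) is split by $\Sp_\infty$.
\end{proof}

A \emph{split tower} over $F$ is a scheme $Y$ obtained from $\Spec F$ by forming split lines finitely many times. Induction and Lemma \ref{lem:split} give two properties. The map $\LL(Y)\to\LL(F(Y))$ is injective. An element of $\LL(Y)$ whose symbol lies in $\coLie(F^\times_\Q)$ comes from $\LL(F)$.

\begin{lemma}\label{lem:transversal}
Let $Z=\{\pi=0\}$ and $C^+$ be connected regular divisors on $X^+$ which meet transversally in a connected scheme $P$. Put $X=X^+\sm Z$ and $C=C^+\sm P$. Then $\Sp_\pi$ maps $I(X,C)$ to $I(Z,P)$. Suppose that this map is surjective in weights $<n$, that $(X,C)$ and $(Z,P)$ are $n$-good, and that $X$ is $n$-aspherical. Then
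$$\LL_n(Z\sm P)=\LL_n(Z)+\Sp_\pi\LL_n(X\sm C).$$
\end{lemma}

\begin{proof}
Let $i,j,c$ be the inclusions of $Z,X,C^+$ in $X^+$. Specialization is induced by a morphism of commutative algebras $j_*\Q_X\to i_*\Q_Z$. By transversality, its restriction to $C^+$ induces the specialization $A(C)\to A(P)$. This gives the first claim.

Transversality also shows that multiplication by the class of $C^+$ is an isomorphism $c^*M(-1)[-2]\to c^!M$ for both $M=j_*\Q_X$ and $M=i_*\Q_Z$. So $\Sp_\pi$ gives a morphism of Gysin triangles. Under \eqref{eq:gysin}, the morphism $B(X,C)\to B(Z,P)$ corresponds to the morphism of algebras $R(X,C)\to R(Z,P)$. In weights $<n$ the latter is surjective on generators, hence on cohomology. By (A3), $\LL_n(B(X,C))\to\LL_n(B(Z,P))$ is surjective. Now apply Lemma \ref{lem:divisor} to both pairs and use $H^2L_n(X)=0$.
\end{proof}

\section{The map $r$}\label{sec:r}

By (R3), relation (R4) depends only on the class of
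\begin{equation}\label{eq:symbol}
\sum_{\iota\in T(n)}\sign(\iota)\,(x_{i_1}-x_{j_1}|\dots|x_{i_n}-x_{j_n})
\end{equation}
modulo shuffles. For independent variables $x_i$, this class is the symbol of $[x]$. This is noted after Theorem C.a in \cite{KRS1}; it also follows by taking the symbol of (R4) for the pair $(x-sy,y)$. Induction with \eqref{eq:cobracket} gives the two facts we need about it.
\begin{itemize}
\item We may take each $\iota$ to be the set of edges of a tree on $\{0,\dots,n\}$. In particular $x_\iota\ne0$ when $x$ is non-constant.
\item The terms in which every pair contains $0$ add up to $(x_0-x_1|\dots|x_0-x_n)$.
\end{itemize}
For $n\ge2$, relation (R3) gives $[a,b,\dots,b]=0$, and then (R4) gives $[\lambda x]=[x]$ for $\lambda\ne0$.

Motivic correlators are due to Goncharov \cite{Gon19}. For their specializations see \cite{GR,CMRR}, and for the map $r$ over number fields see \cite{KRS1}. We give a construction valid over every field.

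\begin{theorem}\label{th:r}
There is a functorial morphism of Lie coalgebras $r\colon\G(F)\to\LL(F)$ which is the identity of $F^\times_\Q$ in weight one. The elements $\Cor(x)=r[x]$ have the following properties.
\begin{enumerate}
\item[(a)] Let $x\in\mathcal O(X)^{n+1}$ be non-constant, with every difference either zero or a unit. Then $\Cor(x)$ is defined in $\LL_n(X)$, compatibly with pullbacks.
\item[(b)] The symbol of $\Cor(x)$ is \eqref{eq:symbol}, with the terms containing a zero letter omitted.
\item[(c)] If the entries of $x$ lie in a discrete valuation ring with uniformizer $\pi$, and the reduction $\bar x$ is non-constant, then $\Sp_\pi\Cor(x)=\Cor(\bar x)$.
\end{enumerate}
\end{theorem}

\begin{proof}
Weight one is clear. Let $n\ge2$ and assume the theorem in lower weights.

\emph{Distinct arguments.} Let $Y\subset\A^{n+1}_\Q$ be the space of tuples with distinct entries. It is a split tower over $\Q$. By \cite{Bor}, $H^i(\Q,\Q(m))=0$ for $m\ge1$ and $i\ne1$. So $Y$ is aspherical in all weights, and $\Lambda^*\LL(Y)$ computes its motivic cohomology. By the Gysin triangles, this cohomology is a free module over that of $\Q$, with a basis of products of units. Hence the kernel of $\delta$ on $\LL_n(Y)$ is the space $H^1(\Q,\Q(n))$ of constants. Also, for $n\ge3$, a class in $H^2(Y,\Q(n))$ is determined by its residues along the divisors $x_i=x_j$.

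The element $\omega=\Lambda^2r(\delta[x])$ lies in $\Lambda^2\LL(Y)$ and is closed. For $n=2$ it is exact by the Steinberg relation. For $n\ge3$ its only possible residues are along $x_j=x_{j+1}$. Such a residue is the difference of the correlators obtained by omitting $x_j$ and $x_{j+1}$, so it vanishes. Thus $\omega=\delta\Cor(x)$ for some $\Cor(x)\in\LL_n(Y)$, unique up to a constant.

The cobrackets of (R1)--(R3) and of the scaling relation vanish by induction, so these relations hold for $\Cor(x)$ up to constants. For translation and scaling, set $b=0$ or $\lambda=1$ to see that the constant is zero. For (R2), use that the rotation has finite order. The sum of $\Cor(x)$ over all permutations of $x_1,\dots,x_n$ is a combination of shuffle sums, hence a constant. Normalize $\Cor(x)$ so that it is zero. Averaging over permutations then shows that the constants in (R3) vanish.

\emph{Arbitrary arguments.} By affine invariance, $\Cor(x)$ is an element of $\LL_n(M_{0,n+2})$, the last marked point being $\infty$. So it has a value at every point of $\ol M_{0,n+2}$. Consider the morphism $\ol M_{0,n+2}\to\PP^{n-1}$ which records the configuration on the component containing $\infty$. Its target is the space of non-constant tuples modulo affine transformations. The fibre over $x\in F^{n+1}$ is a product of spaces $\ol M_{0,k+1}$, one for each group of $k\ge2$ equal entries.

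The generic point of this fibre is the limit of $x+\varepsilon z$ as $\varepsilon\to0$, with $z$ generic. The formal cobracket \eqref{eq:cobracket} commutes with specialization of tuples \cite[\S2.2]{CMRR}. Hence the symbol of the value at this point is the expression in (b), and does not depend on $z$. The open stratum of the fibre is a split tower over $F$, so the value on it comes from $\LL_n(F)$. Call this element $\Cor(x)$. By Lemma \ref{lem:values}, it is the value at every point of the fibre.

This proves (b). For (a), lift $x$ to a stratum by giving each group of equal entries a constant shape. For (c), lift $x$ to a point of $\ol M_{0,n+2}$ over the fraction field, extend it by properness, and apply Lemma \ref{lem:values}. Relations (R1)--(R3) and scaling extend to all $x$ by specializing $x+\varepsilon z$.

\emph{The decomposition relation.} By (b), the word of $\Cor(s,a_1,\dots,a_n)$ on the $s$-line is $(a_1|\dots|a_n)$. By (b) again, the element
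$$\Cor(x-sy)-\sum_\iota\sign(\iota)\Cor(s,x_\iota/y_\iota)$$
has word zero. It is therefore constant by Lemma \ref{lem:split}. Scaling and (c) give
$$\Sp_\infty\Cor(x-sy)=\Cor(y),\qquad\Sp_\infty\Cor(s,a_1,\dots,a_n)=\Cor(1,0,\dots,0)=0.$$
So the constant is $\Cor(y)$, and specializing at $s=0$ gives (R4). Finally, $r$ commutes with $\delta$ because tuples with distinct entries span $\G_n(F)$.
\end{proof}

We record two consequences. Every $\xi\in\LL_n(X)$ on a split line can be written as
\begin{equation}\label{eq:expansion}
\xi=\Sp_\infty\xi+\sum_\nu c_\nu\Cor(s,a^\nu_1,\dots,a^\nu_n),\qquad a_i^\nu\in\Sigma,\ c_\nu\in\Q.
\end{equation}
Also, every specialization of a correlator of weight $\ge2$ is a correlator, since after an affine transformation (c) applies.

\section{Special decomposition relations}\label{sec:special}

Let $E=F(\theta)$ with $\theta\notin F$. Call a non-constant $y\in E^{n+1}$ \emph{special} if either $y\in F^{n+1}$, or
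$$y=(0,\theta-\alpha_1,\dots,\theta-\alpha_n),\qquad\alpha_i\in F.$$
Let $\G'_n$ be the space with the same generators as $\G_n(E)$, with relations (R1)--(R3), and with (R4) imposed only for special $y$.

\begin{theorem}\label{th:special}
Suppose that $[E:F]=d<\infty$ and that every polynomial over $F$ of degree $<d$ splits. Then $\G'_n=\G_n(E)$.
\end{theorem}

The proof is by lowering the degree of $y$. For the dilogarithm, inductions of this kind go back to Rogers; see \cite{DS,Woj}.

\begin{lemma}\label{lem:degree}
Suppose that $k<[E:F]\le\infty$ and that every polynomial over $F$ of degree $\le k$ splits. Let $y$ be a non-constant tuple of polynomials in $\theta$ of degree $\le k$. Then there are a combination $\kappa$ of special tuples, signs $e_\nu$, and finitely many $E$-linear maps $\varphi_\nu\colon E^{n+1}\to E^n$ with the following properties. The kernel of $\varphi_\nu$ consists of the constant tuples, $\varphi_\nu(y)=(1,\dots,1)$, and
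\begin{equation}\label{eq:normal}
[x]=\kappa+\sum_\nu e_\nu[0,\varphi_\nu(x)]
\end{equation}
holds in $\G'_n$ for all non-constant $x$. The same identity holds in $\G_n(E')$ for non-constant tuples $x$ over any extension $E'$ of $E$.
\end{lemma}

\begin{proof}
We use induction on $k$, and may assume that $y_0=0$ and that some entry has degree $k$. Let $y'\in F^{n+1}$ be the tuple of coefficients of $\theta^k$. It is special. Relation (R4) for $(x,y')$ writes $[x]$ as $[y']$ plus a signed sum of terms $[\psi(x)]$, where $\psi(x)=(0,x_\iota/y'_\iota)$. Each $\psi$ is linear, and $\psi(x)$ is constant only when $x$ is. Moreover,
$$\psi(y)=(0,f_1,\dots,f_n)$$
with all $f_i$ monic of degree $k$. If $k=0$ we are done.

Otherwise choose a root $\alpha_i\in F$ of each $f_i$, and put $y''=(0,\theta-\alpha_1,\dots,\theta-\alpha_n)$. Relation (R4) for $(\psi(x),y'')$ writes $[\psi(x)]$ as $[y'']$ plus a signed sum of terms $[\psi'(x)]$. Again $\psi'$ is linear, and $\psi'(x)$ is constant only when $x$ is. Apart from the initial zero, the entries of $\psi'(y)$ have the form
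$$\frac{f_i}{\theta-\alpha_i}\qquad\text{or}\qquad\frac{f_i-f_j}{\alpha_j-\alpha_i}.$$
These are polynomials of degree $<k$. Apply the induction hypothesis to each $\psi'(y)$, and substitute $\psi'(x)$ in the resulting identity. All these steps remain valid over $E'$.
\end{proof}

\begin{proof}[The proof of Theorem \ref{th:special}]
Let $x,y\in E^{n+1}$ be non-constant. Lemma \ref{lem:degree} applies to $y$ with $k=d-1$. Substitute $x-sy$ in \eqref{eq:normal} over $E(s)$. By (R1),
$$[x-sy]=\kappa+\sum_\nu e_\nu[s,\varphi_\nu(x)].$$
Apply $r$ and compare words. This gives $\sum_\iota\sign(\iota)(x_\iota/y_\iota)=\sum_\nu e_\nu(\varphi_\nu(x))$ in $\coLie_n(\Q[E])$. By (R3) and \eqref{eq:normal}, the identity
$$[x]=\kappa+\sum_\iota\sign(\iota)[0,x_\iota/y_\iota]$$
holds in $\G'_n$. We have $[0,1,\dots,1]=0$ in $\G'_n$: use (R3) if $n\ge2$, and (R4) with both tuples equal to $(0,1)$ if $n=1$. Taking $x=y$ now shows that $\kappa=[y]$, which proves (R4).
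\end{proof}

\begin{corollary}\label{cor:primitive}
For every field $F$ the map $\G_n(F)\to\G_n(F(t))$ is injective. Suppose that $n\ge2$ and that $\G_n$ is injective on all finite extensions. Then every $\xi\in\G_n(F(t))$ with $\delta\xi=0$ comes from $\G_n(F)$.
\end{corollary}

\begin{proof}
A finite set of relations (R1)--(R4) over $\ol F(t)$ remains a set of relations after the substitution $t=a$, for all but finitely many $a\in F$. The same holds over $F(t)$, which proves the first claim.

For the second, clear denominators by scaling. Apply Lemma \ref{lem:degree} to $\ol F\subset\ol F(t)$ with $x=y$. It shows that $\G_n(\ol F(t))$ is spanned by special tuples. So over $\ol F(t)$ we can write
$$\xi=c+\sum_\nu c_\nu[t,\alpha_1^\nu,\dots,\alpha_n^\nu],\qquad c\in\G_n(\ol F).$$
Since $\delta\xi=0$, the word of $r\xi$ vanishes. By (R3), $\xi=c$. Substituting a general $a\in F$ gives $\xi(a)=c$. Thus $\xi-\xi(a)$ vanishes over a finite extension of $F(t)$, and hence over $F(t)$.
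\end{proof}

\section{Descent for multiple polylogarithms}\label{sec:descent}

Put $Q_n(F)=\LL_n(F)/r\G_n(F)$. This section proves the following statement.

\begin{theorem}\label{th:descent}
Let $n\ge2$. Assume that every field is $n$-aspherical, and that $r$ is bijective in weights $<n$ for every field. Then $Q_n(K)\to Q_n(\ol K)$ is injective for every field $K$.
\end{theorem}

\subsection{The filtration by degree}

We identify closed points of $\A^1_F$ with monic irreducible polynomials. The next proposition needs weaker assumptions than the theorem.

\begin{proposition}\label{prop:milnor}
Assume that every field is $(n-1)$-aspherical, with $r$ surjective in weights $<n$. Let $X$ be either $\Spec F(t)$, or the complement in $\A^1_F$ of all points of degree $<d$ and some points of degree $d$. Then for $m\le n$ the map $H^iL_m(F)\to H^iL_m(X)$ is bijective for $i\ne1$, and $\LL_m(X)\to\LL_m(F(t))$ is injective.
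\end{proposition}

\begin{proof}
Remove the points one at a time in order of degree, passing to limits where necessary. Suppose that $X$ is an $(n-1)$-aspherical stage, and let $P$ be the next point. For a non-constant tuple $x$ over $F[t]/(P)$, the differences of entries of $\wt x$ are zero or units on $X$. So $\Cor(\wt x)\in\LL(X)$ lifts $\Cor(x)$, and $(X,P)$ is $n$-good.

By Lemma \ref{lem:divisor}, in weights $\le n$ the passage from $X$ to $X\sm P$ is injective on $\LL$, and surjective on $H^iL$ for $i\ne1$. In particular $X\sm P$ is again $(n-1)$-aspherical. The injectivity of $H^iL_m(F)\to H^iL_m(X)$ follows from the retraction $\Sp_\infty$.
\end{proof}

\subsection{Points of minimal degree}

For the rest of this section we make the assumptions of Theorem \ref{th:descent}. Fix $d\ge2$ and a field $F$ over which every polynomial of degree $<d$ splits. Let $U\subset\A^1_F$ be the complement of the rational points, and let $C\subset U$ be the complement of all points of degree $\le d$. Consider the surface
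$$W=\A^1_U\sm\bigcup_f\{s=f(t)\},$$
where $f$ runs over all monic polynomials of degree $d$. Two such polynomials differ by a unit on $U$, so $W$ is a split line over $U$. Its divisor $s=0$ is the curve $C$. Let $\rho\colon\LL(W)\to\LL(C)$ be the restriction.

By Proposition \ref{prop:milnor} and Lemma \ref{lem:split}, the schemes $U$, $C$ and $W$ are $n$-aspherical. Identities of weight $\le n$ on $U$ or $C$ can be checked over $F(t)$.

\begin{proposition}\label{prop:minimal}
The map $\rho$ is surjective in weights $\le n$. In particular, $\LL_n(C)$ is spanned by $\LL_n(F)$ and correlators with arguments in $F(t)$.
\end{proposition}

Let $z$ be a non-constant tuple of polynomials of degree $\le d$, and let $c$ be the tuple of coefficients of $t^d$. The differences of entries of $z-cs$ are zero or units on $W$. Hence $\Cor(z-cs)\in\LL(W)$, and
\begin{equation}\label{eq:lift}
\rho\Cor(z-cs)=\Cor(z).
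\end{equation}

Let $P$ be a point of degree $d$, and write $E=F[t]/(P)=F(\theta)$. The removed section $s=P(t)$ is a copy of $U$, and it meets $s=0$ transversally at the point $P$. Put $\sigma=\Sp_{s-P}\colon\LL(W)\to\LL(U)$. By Lemma \ref{lem:transversal}, $\sigma$ maps $I(W,C)$ to $I(U,P)$.

\begin{lemma}\label{lem:relations}
Let $k<n$. If $\rho$ is surjective in weight $k$, then so is $\sigma\colon I(W,C)\to I(U,P)$.
\end{lemma}

\begin{proof}
Put $\mathcal E=\LL_k(U)/\sigma I_k(W,C)$. We must show that $\mathcal E\to\LL_k(E)$ is injective. For a non-constant $x\in E^{k+1}$, let $\langle x\rangle\in\mathcal E$ be the class of $\Cor(\wt x)$. These classes span $\mathcal E$, by \eqref{eq:expansion} and the surjectivity of $r$ for $F$. They map to $\Cor(x)$. Since $r$ is injective for $E$, it is enough to show that they satisfy (R1)--(R4).

As $\rho$ is surjective, $\sigma$ induces a map $q\colon\LL_k(C)\to\mathcal E$. Let $z$ be a tuple of polynomials of degree $\le d$ such that $z(\theta)$ is non-constant. By Theorem \ref{th:r}(c), $\sigma\Cor(z-cs)=\Cor(z-cP)$. Together with \eqref{eq:lift} this gives
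$$q\Cor(z)=\langle z(\theta)\rangle.$$
So a relation over $E$ holds in $\mathcal E$ as soon as it lifts to a relation over $F(t)$ whose entries are polynomials of degree $\le d$.

The map $x\mapsto\wt x$ is $F$-linear. It therefore lifts (R1)--(R3), and (R4) for $y\in F^{k+1}$. By Theorem \ref{th:special}, only the case $y=(0,\theta-\alpha_1,\dots,\theta-\alpha_k)$ remains. We may assume that $x_0=0$. Put $z_0=0$ and
$$z_i=\wt x_i-\frac{\wt x_i(\alpha_i)}{P(\alpha_i)}\,P\qquad(1\le i\le k).$$
Then $z(\theta)=x$ and $z_i(\alpha_i)=0$. Write (R4) over $F(t)$ for $z$ and $(0,t-\alpha_1,\dots,t-\alpha_k)$. The entries on its right hand side are $0$, $z_i/(t-\alpha_i)$ and $(z_i-z_j)/(\alpha_j-\alpha_i)$. All are polynomials of degree $\le d$. The same terms are omitted over $F(t)$ and over $E$, so this is the required lift.
\end{proof}

\begin{proof}[The proof of Proposition \ref{prop:minimal}]
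The second claim follows from the first by \eqref{eq:expansion}. The first is clear in weight one. Let $2\le m\le n$, and assume it in weights $<m$.

Let $U_1\subset U$ be the complement of finitely many points of degree $d$, and let $P\in U_1$ be another such point. We claim that
\begin{equation}\label{eq:step}
\LL_m(U_1\sm P)\subset\LL_m(U_1)+\rho\LL_m(W).
\end{equation}
Since $\LL_m(U)\subset\rho\LL_m(W)$, the proposition follows from this by induction on the number of points.

Put $W_1=W\times_UU_1$. It is $n$-aspherical and contains $C$. The pair $(W_1,C)$ is $m$-good by the induction hypothesis, and $(U_1,P)$ is $m$-good by the proof of Proposition \ref{prop:milnor}.

Let us check that $\sigma\colon I(W_1,C)\to I(U_1,P)$ is surjective in weights $<m$. Given $\xi\in I(U_1,P)$, choose $\eta\in\LL(W)$ with $\rho\eta=\xi|_C$. Then $\xi-\eta\in I(W_1,C)$, and its image is $\xi-\sigma\eta$. It follows that $\sigma\eta\in I(U,P)$. By Lemma \ref{lem:relations}, $\sigma\eta$ is also in the image, and hence so is $\xi$.

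Lemma \ref{lem:transversal} now gives
$$\LL_m(U_1\sm P)=\LL_m(U_1)+\sigma\LL_m(W_1\sm C).$$
Let $\zeta\in\LL_m(W_1\sm C)$. The section $s=\infty$ is disjoint from all the removed sections, so $\Sp_\infty\zeta\in\LL_m(U_1)$. The generic fibre of $W_1\sm C$ is a split line over $F(t)$. By \eqref{eq:expansion}, on this fibre
$$\zeta=\Sp_\infty\zeta+\sum_\nu c_\nu\Cor(s,g_1^\nu,\dots,g_m^\nu),$$
where each $g_i^\nu$ is zero or monic of degree $d$. Terms with all $g_i^\nu$ equal vanish by (R3). The others are sent by $\sigma$ to $\Cor(P,g_1^\nu,\dots,g_m^\nu)$, which lies in the image of $\rho$ by \eqref{eq:lift}. This proves \eqref{eq:step}.
\end{proof}

\subsection{A reciprocity law}

\begin{proposition}\label{prop:onestep}
For $E=F[t]/(P)$ of degree $d$, the map $Q_n(F)\to Q_n(E)$ is injective.
\end{proposition}

\begin{proof}
Suppose that $c\in\LL_n(F)$ becomes $\sum c_\nu\Cor(x^\nu)$ over $E$. Then
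$$\xi=c-\sum c_\nu\Cor(\wt x^\nu)\in I_n(U,P).$$
Let $z$ be a linear functional on $\LL_n(F)$ which vanishes on correlators. We have to show that $z(c)=0$.

Specializations of correlators are correlators. So by Proposition \ref{prop:minimal}, the functional $z\circ\Sp_a$ on $\LL_n(C)$ does not depend on $a\in\PP^1(F)$. Denote it again by $z$. Then $z(\xi)=z(c)$.

Put $V=U\sm P$. We claim that there is $y\in\LL_{n+1}(V)$ with
\begin{equation}\label{eq:y}
(z\wedge\ord_P)(\delta y)=\pm z(\xi).
\end{equation}
Assume this for the moment. For $a\in\PP^1(F)$, the morphism \eqref{eq:spord} sends $\delta y$ into $\Lambda^2\LL(F)$. Hence $(z\wedge\ord_a)(\delta y)=0$. On $\LL_1(V)$ we have
$$d\cdot\ord_P+\sum_{a\in\PP^1(F)}\ord_a=0.$$
So the left hand side of \eqref{eq:y} vanishes, and $z(c)=0$.

It remains to construct $y$. Replace $A(U)$ by its minimal model. Let $A'=\Q\oplus\Q\varepsilon$, with $\varepsilon$ of weight $n$ and degree one. Define $A(U)\to A'$ by sending a generator $v\in\LL_n(U)$ to $z(v)\varepsilon$, and the other generators to zero. For an $A(U)$-module $M$, the sequence $0\to\Q\varepsilon\to A'\to\Q\to0$ gives a functorial operator
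$$\partial\colon H^i(M\otimes_{A(U)}\Q)_m\to H^i(M\otimes_{A(U)}\Q)_{m-n}.$$

First take $M=A(E)$, with its relative minimal model over $A(U)$. The relative generators of weight $<n$ have degree $0$. The element $\xi$ corresponds to a relative generator $u$ of weight $n$ and degree $0$, whose differential is $\xi$ plus decomposable terms. This generator is closed in $R(U,P)$, and $\partial[u]=\pm z(\xi)$.

Next take $M=A(V)$, again with its relative minimal model. The relative generators of weight $\le n$ have degree $1$, and the only one of weight one is the function $P$. By \eqref{eq:gysin}, $[u]$ corresponds to a class in $H^1(B(U,P)_{n+1})$. Decomposables of this weight have degree $\ge2$, so the class is represented by a relative generator $y$.

The linear part of its differential lies in the kernel of $H^2L_{n+1}(U)\to H^2L_{n+1}(V)$. This kernel is zero, because $H^2L_{n+1}(U)=H^2L_{n+1}(F)$ and $\Sp_\infty$ is a retraction. So $y\in\LL_{n+1}(V)$. As $y$ is closed in $B(U,P)$, we have $\delta y\in\LL(U)\wedge\LL(V)$. Since $\ord_P$ vanishes on $\LL_1(U)$, it follows that
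$$\partial[y]=\pm(z\wedge\ord_P)(\delta y)\cdot[P].$$
The residue $A(V)\to A(E)(-1)[-1]$ is $A(U)$-linear, so it commutes with $\partial$ up to sign. It sends $[y]$ to $[u]$ and $[P]$ to $\pm1$. This proves \eqref{eq:y}.
\end{proof}

\begin{proof}[The proof of Theorem \ref{th:descent}]
Let $c\in Q_n(K)$ be non-zero. The functor $Q_n$ commutes with filtered colimits. By Zorn's lemma there is a maximal field $F$ with $K\subset F\subset\ol K$ over which $c$ is non-zero. If $F\ne\ol K$, choose an extension $E/F$ of minimal degree $d>1$. Then every polynomial over $F$ of degree $<d$ splits. By Proposition \ref{prop:onestep}, $c$ is non-zero over $E$, a contradiction.
\end{proof}

\section{A vanishing statement}\label{sec:vanishing}

We work in the derived category of functors from countable fields to $\Q$-vector spaces. Call an object $\Phi$ \emph{stable} if $\Phi(K)\to\Phi(K')$ is a quasi-isomorphism for every purely transcendental extension $K'/K$. If $\Phi$ commutes with filtered colimits, it is enough to check this for $K'=K(t)$.

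\begin{theorem}\label{th:vanishing}
If $\Phi$ is stable and $n\ge1$, then $\RHom(L_n,\Phi)=0$.
\end{theorem}

We deduce it from a statement on group homology. The proof uses complexes of tuples in general position, as in \cite{Sus84}.

\begin{lemma}\label{lem:group}
Let $G$ be a finite product of groups $GL_N$, and let $\wt C(G)$ be the functor of reduced rational chains of the discrete group $G(K)$. If $\Phi$ is stable, then $\RHom(\wt C(G),\Phi)=0$.
\end{lemma}

\begin{proof}
Let $C_p(K)=\Q[G(K)\backslash G(K)^{p+1}]$ be the homogeneous chain complex. Call $(g_0,\dots,g_p)$ \emph{generic} if $(g_0^{-1}g_1,\dots,g_0^{-1}g_p)$ maps $\Spec K$ to the generic point of $G^p_\Q$. Generic tuples span a functorial subcomplex $C'\subset C$.

The functor $C'_p$ is freely spanned by the embeddings $\Q(G^p)\to K$. By Yoneda's lemma,
$$\RHom(C'_p,\Phi)=\Phi(\Q(G^p))\simeq\Phi(\Q),$$
since $G$ is a rational variety. Compare $C'$ term by term with the chain complex of the trivial group. We see that the augmentation $C'\to\Q$ induces an isomorphism on $\RHom(-,\Phi)$.

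It remains to prove that $\RHom(M,\Phi)=0$ for $M=C/C'$. Let $K$ have infinite transcendence degree. Any finite set of generic tuples can be coned off by an element of $G(K)$ which is generic over the field generated by their entries. So generic tuples form a free resolution of the $G(K)$-module $\Q$, and $M(K)$ is acyclic.

For a functor $M$ put $M_\infty(K)=M(K(t_1,t_2,\dots))$. We have just shown that $M_\infty=0$. For any $f\colon M\to\Phi[i]$, the composition with the isomorphism $\Phi[i]\to\Phi_\infty[i]$ factors through $M_\infty$. Hence $f=0$.
\end{proof}

\begin{proof}[The proof of Theorem \ref{th:vanishing}]
Let $\mathcal N$ be the smallest subcategory which contains all the $\wt C(G)$ and is closed under shifts, colimits and retracts. By Lemma \ref{lem:group}, it is enough to show that $L_n\in\mathcal N$. The category $\mathcal N$ is closed under tensor products, because $\wt C(G)\otimes\wt C(G')$ is a retract of $\wt C(G\times G')$. By (A2), it is therefore enough to show that $A_m\in\mathcal N$ for $m\ge1$.

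Let $X(K)=BGL(K)^+$. The reduced rational chains of every power of $X$ are colimits of objects $\wt C(G)$. Each delooping $B^kX$ is the realization of a multisimplicial space whose terms are powers of $X$, so its reduced chains lie in $\mathcal N$. Shifting by $k$ and passing to the colimit, we find that the connected cover of the rational $K$-theory spectrum lies in $\mathcal N$. This functor is $\bigoplus_{m\ge1}A_m[2m]$ by \cite[Chapter 14]{CD}.
\end{proof}

\section{The proof of the main result}\label{sec:proof}

All the functors below commute with filtered colimits. So it is enough to prove their vanishing on countable fields.

\subsection{The proof of Theorem \ref{th:weight}}

In weight one, $L_1(F)=F^\times_\Q[-1]$ and $r$ is bijective. Let $2\le m\le n+1$. Assume by induction that every field is $(m-1)$-aspherical, with $r$ surjective in weights $<m$.

By Proposition \ref{prop:milnor}, the functor $\tau^{\ge2}L_m$ is stable. By Theorem \ref{th:vanishing}, the canonical morphism $L_m\to\tau^{\ge2}L_m$ is zero. Hence $H^iL_m=0$ for $i\ge2$. If $m=n+1$, we are done.

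Let $m\le n$. By Beilinson--Soul\'e vanishing and (A2), every field is now $m$-aspherical, so $L_m=\LL_m[-1]$. The map $r$ is bijective in weights $<m$. Thus Theorem \ref{th:descent} applies in weight $m$.

We check that $Q_m$ is stable. The map $Q_m(F)\to Q_m(F(t))$ is injective, with retraction $\Sp_\infty$. Let $\xi\in\LL_m(F(t))$. The scheme $\Spec\ol F(t)$ is a split line over $\ol F$. By \eqref{eq:expansion}, the class of $\xi-\Sp_\infty\xi$ vanishes in $Q_m(\ol F(t))$. By Theorem \ref{th:descent} for $K=F(t)$, it vanishes in $Q_m(F(t))$.

So $Q_m$ is stable. By Theorem \ref{th:vanishing}, the surjection $\LL_m\to Q_m$ is zero. Hence $r$ is surjective in weight $m$. \qed

\subsection{The proof of Theorem \ref{th:main}}

\emph{(i) implies (ii).} We prove injectivity by induction on the weight. If $\xi\in\G_n(F)$ vanishes over $E$, then $\delta\xi=0$ by induction. So $\xi$ lies in $H^1(\G(F))_n\cong K^{(n)}_{2n-1}(F)$. Rational $K$-theory is injective on finite extensions, so $\xi=0$.

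By Corollary \ref{cor:primitive} and (i), the map $H^1(F,\Q(n))\to H^1(F(t),\Q(n))$ is surjective for $n\ge2$. Let $\beta\in H^{-k}(F,\Q(m))$ with $k\ge0$ and $m\ge1$. The class
$$\beta\cdot\{t_0,\dots,t_k\}\in H^1(F(t_0,\dots,t_k),\Q(m+k+1))$$
comes from $F$. Its iterated residue is $\pm\beta$, so $\beta=0$.

\emph{(ii) implies (iii).} This is Corollary \ref{cor:primitive}.

\emph{(iii) implies (iv).} By Theorem \ref{th:weight}, it is enough to prove that $r$ is injective. Let $n\ge2$, and assume this in weights $<n$. Theorem \ref{th:weight} gives $L_n=\LL_n[-1]$ and an exact sequence of functors
$$0\to N\to\G_n\xrightarrow{\ r\ }\LL_n\to0.$$
Since $r$ is injective in lower weights, $\delta$ vanishes on $N$. By (iii), every element of $N(F(t))$ comes from $\G_n(F)$. Both $\G_n$ and $\LL_n$ are injective on $F\subset F(t)$, so $N$ is stable. Theorem \ref{th:vanishing} gives $\mathrm{Ext}^1(\LL_n,N)=0$. Thus there is a functorial retraction $p\colon\G_n\to N$. We show that $p=0$.

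As $N$ is stable, there is $c\in N(\Q)$ such that $p[0,u_1,\dots,u_n]=c$ whenever the $u_i$ are algebraically independent over $\Q$. Relation (R3) gives $nc=0$, so $c=0$. Now let $x\in F^{n+1}$ be non-constant, and let $y_0,\dots,y_n$ be independent variables over $F$. In $\G_n(F(y))$ we have
$$[x]=[0,y_1-y_0,\dots,y_n-y_0]-\sum_\iota\sign(\iota)[0,y_\iota/x_\iota].$$
Each $\iota$ is a tree. So in every term on the right, the last $n$ entries are algebraically independent. Therefore $p[x]=0$ in $N(F(y))=N(F)$. Hence $p=0$ and $N=0$.

\emph{(iv) implies (i).} The minimal model of $A(F)$ is the Chevalley--Eilenberg complex of $\LL(F)$. So the natural map $H^1(F,\Q(n))\to\LL_n(F)$ is an isomorphism onto the kernel of $\delta$. The isomorphism $r$ identifies this kernel with $H^1(\G(F))_n$. \qed

\end{document}
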